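# The Hitchin metric as a limit of hyperkähler metrics around singular fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study hyperkähler metrics near a singular fibre of a Lagrangian fibration, when the base becomes large and the volume of the fibres is fixed. We prove that Yau's Ricci-flat metrics on a compact moduli space of sheaves on a K3 surface converge, around the fibre over a multiple curve $nX$, to the Hitchin metric for Higgs bundles of rank $n$ on $X$. We also determine limits of the Hitchin metric along rays $(E,t\theta)$ with singular spectral curve. If that curve is $k\Sigma$ with $\Sigma$ smooth, the limit is the Hitchin metric of rank $k$ on $\Sigma$. If it has only cusps $y^p=x^q$, the limit is the product of a flat space and complete hyperkähler manifolds attached to the cusps.

MSC: 53C26, 14D21, 14H70, 32Q25.

Keywords: Hitchin metric, Lagrangian fibration, singular fibre, Ricci-flat metric.

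## 1 Introduction

### 1.1 The Hitchin metric around infinity

#### 1.1.1 Hitchin metric

Fix a compact connected Riemann surface $X$ of genus at least $2$, and coprime integers $n\geq1$ and $\chi$. Let $\mathcal M_H(X,n,\chi)$ be the moduli space of stable Higgs bundles $(E,\theta)$ of rank $n$ with $\chi(E)=\chi$. It carries a complete hyperkähler metric $g_H$, the Hitchin metric [H1]. We write $\omega_H$ for its Kähler form.

The characteristic polynomial of $\theta$ defines the Hitchin fibration
$$\Phi_H:\mathcal M_H(X,n,\chi)\to\bigoplus_{j=1}^nH^0(X,K_X^j).$$
A point $a=(a_j)$ of the base determines a spectral curve $\Sigma_a\subset T^*X$. We put $t\cdot a=(t^ja_j)$. If $\Sigma_a$ is smooth, the fibre over $a$ is a Picard variety of $\Sigma_a$. We normalize $g_H$ so that $\omega_H$ gives the principal polarization of these fibres. For $n=1$ we obtain the flat manifold $T^*\mathrm{Jac}(X)$, which makes sense in every genus.

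#### 1.1.2 Smooth spectral curves

Gaiotto, Moore and Neitzke [GMN] predicted that $g_H$ approaches the semi-flat metric exponentially fast along $(E,t\theta)$ if the spectral curve is smooth. After the works [MSWW, DN, Fre], Mochizuki proved this in every rank [Mo1, Mo2]. In particular, the moduli space near $\Phi_H^{-1}(t\cdot a)$ looks like $T^*\mathrm{Jac}(\Sigma_a)$ for large $t$.

#### 1.1.3 Singular fibres

To understand the whole end of the moduli space, one must also know what happens when $\Sigma_a$ is singular. In rank two, He, Horn and Li [HHL] studied the restriction of $g_H$ to the subintegrable systems of [H2]. Fredrickson and Zimet [FZ] constructed local models of Ooguri–Vafa type. We are not aware of an earlier result which identifies the limit of $g_H$ around a fibre over a cuspidal or a non-reduced spectral curve.

The same question arises for the collapsing Ricci-flat metrics on a compact hyperkähler manifold with a Lagrangian fibration. Their behaviour near smooth fibres and their Gromov–Hausdorff limits are known [GTZ, TZ]. The singular fibres of elliptic K3 surfaces were treated by gluing in [GW, CVZ]. In higher dimensions the singular fibres are not isolated, which makes gluing difficult. We treat both questions by one method, which does not use an approximate solution.

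### 1.2 Main results

**Definition 1.1.** Let $(Y_t,g_t)$ be Kähler manifolds with compact subsets $F_t$. They *converge around $F_t$* to a complete Kähler manifold $(N,g)$ if there are open sets $N_t\subset N$ and smooth open embeddings $\Psi_t:N_t\to Y_t$ with the following properties as $t\to\infty$.

- Every compact subset of $N$ is eventually contained in $N_t$.
- The pulled back metrics and complex structures converge to those of $N$ in $C^\infty_{\rm loc}$.
- There is a fixed compact set $K\subset N$ such that eventually $F_t\subset\Psi_t(K)$.

#### 1.2.1 Compact hyperkähler manifolds

Let $S$ be a projective K3 surface. Let $\Gamma\subset S$ be a curve such that $|\Gamma|$ contains a smooth connected curve of genus $m\geq2$. Let $Y$ be the moduli space of semistable sheaves with Mukai vector $(0,\Gamma,\chi)$. We assume that this vector is primitive and the polarization is generic, so that all these sheaves are stable. Then $Y$ is a compact irreducible hyperkähler manifold, and the support map $f:Y\to|\Gamma|\simeq\mathbb P^m$ is a Lagrangian fibration [Mu, Y, BM].

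Let $\kappa$ be an ample rational class on $Y$, scaled to give the principal polarization of the smooth fibres. Let $g_R$ be Yau's Ricci-flat metric in the class
$$\kappa+R^2f^*c_1(\mathcal O(1)).$$

**Theorem 1.2** (Theorem 5.4). *Suppose that $\Gamma=nX$ for a smooth connected curve $X$ of genus at least $2$. As $R\to\infty$, $(Y,g_R)$ converges around $f^{-1}(\Gamma)$ to $(\mathcal M_H(X,n,\chi),g_H)$.*

Donagi, Ein and Lazarsfeld [DEL] showed that $Y$ degenerates algebraically to the Hitchin system. Theorem 1.2 says that the metrics follow this degeneration. So, for these curves, the metric defined by gauge theory is recovered from the complex Monge–Ampère equation on a compact manifold.

#### 1.2.2 Non-reduced spectral curves

**Theorem 1.3** (Theorem 5.4). *Suppose that $\Sigma_a=k\Sigma$ for a smooth curve $\Sigma$. As $t\to\infty$, $(\mathcal M_H(X,n,\chi),g_H)$ converges around $\Phi_H^{-1}(t\cdot a)$ to $(\mathcal M_H(\Sigma,k,\chi),g_H)$.*

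The case $k=1$ is the flat limit of §1.1.2.

#### 1.2.3 Reduced curves

For coprime integers $p,q\geq2$, we put
$$I_{p,q}=\{(a,b)\in\mathbb Z_{\geq0}^2\mid (a+1)p+(b+1)q<pq\}.$$
This set has $(p-1)(q-1)/2$ elements. For $c\in\mathbb C^{I_{p,q}}$, consider the curve
$$y^p-x^q+\sum_{(a,b)\in I_{p,q}}c_{ab}x^ay^b=0,\tag{1.1}$$
completed by one smooth point at infinity. Let $\mathcal N_{p,q}\to\mathbb C^{I_{p,q}}$ be the relative compactified Jacobian of degree $0$ of this family. It is an integrable system of Argyres–Douglas type [AD].

**Theorem 1.4** (Theorem 5.6, Proposition 5.7). *Let $\Gamma$ be a reduced spectral curve $\Sigma_a$, or a reduced curve as in §1.2.1. Consider the corresponding metrics and fibres as in Theorem 1.3 or Theorem 1.2.*

1. *Suppose that $\Gamma$ is irreducible, and that its singularities are analytically $y^{p_i}=x^{q_i}$ with $\gcd(p_i,q_i)=1$. Let $\widetilde\Gamma$ be the normalization. Then the metrics converge around the fibre to the Riemannian product*
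$$T^*\mathrm{Jac}(\widetilde\Gamma)\times\prod_i(\mathcal N_{p_i,q_i},g_{p_i,q_i}).$$
*Here $g_{p,q}$ is a complete hyperkähler metric which depends only on $(p,q)$.*

2. *Suppose that a section of the dualizing sheaf $\omega_\Gamma$ has a non-zero residue along some branch of $\Gamma$. Then the volumes of the unit balls centred on the fibre tend to $0$.*

In rank two, put $D=(\operatorname{tr}\theta)^2-4\det\theta$ and assume $D\neq0$. If all zeros of $D$ have odd order, the first case occurs. Otherwise the second case occurs, unless $D$ is the square of a $1$-form with a single zero. So if $X$ has no such $1$-form, we obtain all non-collapsed limits along rays with $D\neq0$.

**Remark 1.5.** We do not obtain rates of convergence, and we do not treat singular moduli spaces or all singular curves. We expect $g_{p,q}$ to be the $L^2$-metric of a moduli space of wild harmonic bundles, but we do not prove this. It is characterized by Proposition 4.2.

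### 1.3 Outline

All the convergence statements follow from Theorem 4.4, which concerns general Lagrangian fibrations.

The starting point is an exact identity. The horizontal part of a hyperkähler metric, averaged over a fibre, is the special Kähler metric (Lemma 2.2). Suppose that the Hamiltonian vector fields of the fibration are bounded by a constant $A$. Then the identity controls the Kähler potential in $L^1$, including near the singular fibres. This gives a mean value inequality which is uniform as the base becomes large (Proposition 3.3).

The squared lengths of the Hamiltonian vector fields are subharmonic, and their averages over fibres are cohomological. Hence the bound $A$ improves, over a smaller ball, to a bound independent of $A$ (Proposition 3.4). We iterate this from the scale of the base down to the scale of the fibres. The result is a complete limit, which we identify by a Liouville argument (Proposition 4.2). In §5 we construct the algebraic degenerations to which the theorem is applied.

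## 2 Preliminaries

### 2.1 Integrable systems

#### 2.1.1 Some notation

We put $dd^c=\sqrt{-1}\partial\bar\partial$ and $\Delta_\omega=\operatorname{tr}_\omega dd^c$. For a $(1,0)$-vector $\xi$, we put $|\xi|^2_\omega=-\sqrt{-1}\,\omega(\xi,\bar\xi)$. Let $U(r)\subset\mathbb C^m$ be the ball of radius $r$ centred at $0$.

**Definition 2.1.** An *integrable system* over a domain $B\subset\mathbb C^m$ consists of:

- a holomorphic symplectic manifold $(M,\Omega)$ of dimension $2m$;
- a proper surjective holomorphic map $f=(z_1,\dots,z_m):M\to B$ with connected fibres, whose smooth fibres are Lagrangian;
- a $\mathbb Q$-line bundle $L$ on $M$ which is ample on each fibre.

An *$L$-metric* is a Kähler form which, over each relatively compact ball in $B$, is the first Chern form of a smooth Hermitian metric on $L$.

Two $L$-metrics differ by $dd^c$ of a function over each such ball. We put $\mu=\Omega^m\wedge\overline\Omega^m/(m!)^2$. Let $B'\subset B$ be the set of regular values of $f$. The union of the singular fibres is a nowhere dense analytic subset of $M$.

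#### 2.1.2 Hamiltonian vector fields

For a holomorphic $1$-form $\alpha$ on $B$, let $\xi_\alpha$ be the holomorphic vector field with $\iota_{\xi_\alpha}\Omega=f^*\alpha$. We put
$$\xi_j=\xi_{dz_j},\qquad T(\omega)=\sum_j|\xi_j|^2_\omega,\qquad \square=\sum_j\xi_j\bar\xi_j.$$
Then
$$|\xi_\alpha|^2_{\omega+dd^c\phi}=|\xi_\alpha|^2_\omega+\xi_\alpha\bar\xi_\alpha\phi,\qquad T(\omega+dd^c\phi)=T(\omega)+\square\phi.\tag{2.1}$$

A smooth fibre $F$ is a torus, the $\xi_j$ form an invariant frame of it, and $\square$ is a flat Laplacian on it. Let $\langle v\rangle$ be the mean of a function $v$ over $F$ for the Haar measure. This is the measure induced by $\mu$, because the $\xi_j$ preserve $\mu$. By (2.1), $\langle|\xi_\alpha|^2_\omega\rangle$ is the same for all $L$-metrics $\omega$.

Let $Q\subset B'$ be compact. For real functions and the fibres over $Q$, the standard estimates on flat tori give
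$$\operatorname{osc}_F\phi\leq C_Q\sup_F|\square\phi|,\qquad \int_{f^{-1}(Q)}|v-\langle v\rangle|^2\mu\leq C_Q\int_{f^{-1}(Q)}\sum_j|\xi_jv|^2\mu.\tag{2.2}$$

#### 2.1.3 Compatible metrics

A Kähler form $\omega$ is *compatible* with $\Omega$ if each cotangent space has a basis $e_j,v_j$ $(1\leq j\leq m)$ such that
$$\omega=\sqrt{-1}\sum(e_j\wedge\bar e_j+v_j\wedge\bar v_j),\qquad \Omega=\sum e_j\wedge v_j.\tag{2.3}$$
This means that $\omega$ is hyperkähler with holomorphic symplectic form $2\Omega$. If $\omega$ is compatible with $t\Omega$ for some $t>0$, it is Ricci-flat, and
$$\frac{\omega^{2m}}{(2m)!}=t^{2m}\mu,\qquad T(\omega)=t^2\sum_j|dz_j|^2_\omega.\tag{2.4}$$

### 2.2 Integration along the fibres

Let $\omega$ and $\omega_\phi=\omega+dd^c\phi$ be $L$-metrics, and let $V=\int_F\omega^m/m!$. We define currents on $B$ by
$$P(\omega)=\frac{f_*(\omega^{m+1})}{(m+1)!\,V},\qquad \omega_{\rm sK}=\frac{f_*(\Omega\wedge\overline\Omega\wedge\omega^{m-1})}{(m-1)!\,V},$$
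$$\mathcal E_\omega(\phi)=\frac1{(m+1)!\,V}\sum_{k=0}^mf_*\bigl(\phi\,\omega^k\wedge\omega_\phi^{m-k}\bigr).$$
They are smooth on $B'$ and have no mass on its complement. The form $\omega_{\rm sK}$ is the special Kähler form (compare [H2]), and $\mathcal E_\omega$ is the fibrewise Monge–Ampère energy.

**Lemma 2.2.**

1. *On $B'$, $\mathcal E_\omega(\phi)$ is the mean of $\phi$ for a probability measure on the fibre. On $B$, we have $dd^c\mathcal E_\omega(\phi)=P(\omega_\phi)-P(\omega)$.*
2. *$\omega_{\rm sK}$ does not depend on the $L$-metric $\omega$.*
3. *If $\omega$ is compatible with $t\Omega$, then $P(\omega)=t^2\omega_{\rm sK}$.*

**Proof.** The first claim holds because each $\omega^k\wedge\omega_\phi^{m-k}$ has mass $m!\,V$ on a fibre, and $f_*$ commutes with $dd^c$.

Replacing $\omega$ by $\omega_\phi$ changes $\omega_{\rm sK}$ by $dd^c$ of the fibre integral of an $(m,m)$-form divisible by $\Omega$. That integral is zero, since the fibres are Lagrangian.

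For the third claim we may assume $t=1$. The group $Sp(m)$ acts transitively on complex Lagrangian subspaces. So at a point of a smooth fibre we may choose (2.3) such that the $e_j$ span the cotangent space of the base. Write $\omega=\omega_e+\omega_v$ accordingly. For any $(m-1,m-1)$-form $\beta$ on $B$, we have
$$\frac{\omega^{m+1}}{(m+1)!}\wedge f^*\beta=\omega_e\wedge\frac{\omega_v^m}{m!}\wedge f^*\beta=\Omega\wedge\overline\Omega\wedge\frac{\omega^{m-1}}{(m-1)!}\wedge f^*\beta .$$
Integration proves the claim. ∎

### 2.3 Manifolds of non-negative Ricci curvature

On a complete manifold with $\mathrm{Ric}\geq0$, we use the Bishop–Gromov inequality and the following two facts.

- **Mean value inequality** [LS]. Let $v\geq0$ be locally Lipschitz with $\Delta v\geq-b$ weakly on $B(x,r)$, where $b\geq0$. Then $v(x)\leq C\bigl(br^2+\operatorname{vol}B(x,r)^{-1}\int_{B(x,r)}v\bigr)$, and $C$ depends only on the dimension. The case $b>0$ follows from the case $b=0$ on the product with a line.
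- **Bounded subharmonic functions** [PL]. The mean of a bounded subharmonic function over $B(x,r)$ tends to its supremum as $r\to\infty$.

## 3 Estimates across the singular fibres

### 3.1 Setting

A *family of integrable systems* consists of a complex manifold $\mathcal X$, a proper holomorphic map $(f,\tau):\mathcal X\to\mathcal B$ to an open subset of $\mathbb C^m\times\mathbb C$, a relative holomorphic $2$-form and a $\mathbb Q$-line bundle $L$. We require that $\tau$ is a submersion, and that each of its fibres $(M_\tau,\Omega_\tau,f,L)$ is an integrable system. We put $M_\tau(r)=M_\tau\cap f^{-1}(U(r))$.

Fix a compact set $I\subset\mathbb C$ with $\overline{U(5)}\times I\subset\mathcal B$. Since $L$ is relatively ample, it has a Chern form $\omega_0$ which is Kähler near the preimage of this set.

Let $\tau\in I$, $t\geq1$ and $A\geq1$. An $L$-metric $\omega$ on $M_\tau(5)$ is called *$(t,A)$-bounded* if:

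- it is compatible with $t\Omega_\tau$;
- $(M_\tau(5),\omega)$ is an open subset of a complete Ricci-flat manifold;
- $T(\omega)\leq A$.

In this section, constants may depend on the family, $I$ and $A$. Unless stated otherwise, they do not depend on $\tau$, $t$ or $\omega$.

Since $I$ is compact, in each proof we may take $\tau$ close to a given $\tau_0\in I$. Then $B'$ denotes the set of regular values for $\tau_0$. A compact subset of $B'$ consists of regular values for all nearby $\tau$, and (2.2) holds uniformly. We use holomorphic charts of $\mathcal X$ in which $\tau$ is a coordinate.

### 3.2 Kähler potentials

**Lemma 3.1.** *There are a compact set $Q_0\subset B'\cap U(9/2)$ and $C>0$ with the following property. For $\tau$ near $\tau_0$, and any smooth $\varphi$ on $M_\tau(9/2)$ with $\omega_0+dd^c\varphi\geq0$,*
$$\sup_{M_\tau(4)}\varphi\leq C\Bigl(1+\sup_{f^{-1}(Q_0)}|\varphi|\Bigr),\qquad\int_{M_\tau(4)}|\varphi|\,\mu\leq C\Bigl(1+\sup_{f^{-1}(Q_0)}|\varphi|\Bigr).$$

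**Proof.** Let $Z$ be the union of the singular fibres of $M_{\tau_0}$, and let $x\in\overline{M_{\tau_0}(4)}$. Choose coordinates centred at $x$ whose first axis is not contained in $Z$. Then there is a small polydisc $D_1\times D'$ such that $\partial D_1\times\overline{D'}$ is disjoint from $Z$. Choose a ball in this polydisc which contains $x$ and whose centre $x'$ is not in $Z$.

In the chart, $\varphi$ is plurisubharmonic up to a uniformly bounded function. The maximum principle bounds it from above on the polydisc by its values on $\partial D_1\times\overline{D'}$. The sub-mean value inequality then bounds its $L^1$-norm on the ball in terms of these values and $\varphi(x')$.

Finitely many such balls cover $\overline{M_\tau(4)}$ for all $\tau$ near $\tau_0$. We take for $Q_0$ a compact neighbourhood of the images of the sets $\partial D_1\times\overline{D'}$ and the points $x'$. ∎

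**Lemma 3.2.** *A $(t,A)$-bounded metric can be written as $\omega=\omega_0+t^2dd^c\varphi$ on $M_\tau(9/2)$, with $|\varphi|\leq C$ over $Q_0$. Consequently,*
$$\sup_{M_\tau(4)}\varphi\leq C,\qquad\int_{M_\tau(4)}|\varphi|\,\mu\leq C,\qquad\int_{M_\tau(7/2)}t^{-2}\omega\wedge\omega_0^{2m-1}\leq C.$$

**Proof.** Write $\omega=\omega_0+dd^c\phi$. By Lemma 2.2,
$$dd^c\mathcal E_{\omega_0}(\phi)=t^2\omega_{\rm sK}-P(\omega_0).$$
The closed positive currents $\omega_{\rm sK}$ and $P(\omega_0)$ can be computed from $\Omega_\tau$ and $\omega_0$, so their masses on $U(5)$ are uniformly bounded. Hence they have potentials $K_1,K_2$ on $U(9/2)$ with uniformly bounded $L^1$-norms. Both currents are uniformly smooth near $Q_0$, so $|K_1|+|K_2|\leq C$ on $Q_0$.

After subtracting a pluriharmonic function on the base from $\phi$, we have $\mathcal E_{\omega_0}(\phi)=t^2K_1-K_2$. By (2.1) and (2.2), the oscillation of $\phi$ on each fibre over $Q_0$ is bounded. So $\varphi=t^{-2}\phi$ is bounded over $Q_0$.

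Since $t\geq1$, we have $\omega_0+dd^c\varphi\geq0$. Lemma 3.1 gives the first two estimates. The third follows by integrating by parts against a cut-off function. ∎

### 3.3 A uniform mean value inequality

The next proof combines the John–Nirenberg and Bishop–Gromov inequalities, following an idea of Y. Li [YL].

**Proposition 3.3.** *Let $\omega$ be $(t,A)$-bounded.*

1. *The diameter of $M_\tau(2)$ in the ambient complete manifold is at most $Ct$.*
2. *If $v\geq0$ is locally Lipschitz on $M_\tau(3)$ and $t^2\Delta_\omega v\geq-b$ with $b\geq0$, then*
$$\sup_{M_\tau(2)}v\leq C\Bigl(b+\int_{M_\tau(3)}v\,\mu\Bigr).$$

**Proof.** We measure distances by $t^{-2}\omega$. By (2.4), $\mu$ extends to the ambient manifold as a constant multiple of the Riemannian measure. Also by (2.4), the $dz_j$ are bounded. So there is $r_0\in(0,1)$, depending only on $A$, such that $B(x,r_0)\subset M_\tau(3)$ for every $x\in M_\tau(2)$.

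Fix such an $x$, and let $d$ be the distance from $x$. Cover $\overline{M_\tau(3)}$ by finitely many coordinate balls whose triples lie in $M_\tau(7/2)$. The square of the Euclidean gradient of $d$ is bounded by a constant times the Euclidean trace of $t^{-2}\omega$. Lemma 3.2 and Lelong's monotonicity formula for closed positive forms give
$$\int_{D_r}|\nabla d|^2\leq Cr^{4m-2},\qquad\text{hence}\qquad\int_{D_r}|\nabla d|\leq Cr^{4m-1},$$
on small Euclidean balls $D_r$ of radius $r$.

By the John–Nirenberg inequality [GT, Theorem 7.21], $\exp(c|d-\bar d|)$ has bounded integral on each coordinate ball, where $\bar d$ is the mean over that ball. The means over overlapping balls differ by bounded amounts, and $M_\tau(3)$ is connected. So there is a number $a\geq0$ with
$$\int_{M_\tau(3)}e^{c|d-a|}\mu\leq C.\tag{3.1}$$

By (3.1), $B(x,a+C)$ contains more than half of the measure of $M_\tau(3)$. The Bishop–Gromov inequality gives the first inequality below, and (3.1) gives the second:
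$$C^{-1}(a+1)^{-4m}\leq\mu(B(x,r_0))\leq Ce^{-ca}.$$
Therefore $a\leq C$ and $\mu(B(x,r_0))\geq C^{-1}$. Any two of the balls $B(x,C)$ meet, which proves the first claim. The mean value inequality on $B(x,r_0)$ proves the second. ∎

### 3.4 Improvement of the bound

Let $\alpha$ be a holomorphic $1$-form near $\overline{U(5)}$. Let $G_\alpha$ be the supremum of $\langle|\xi_\alpha|^2\rangle$ over the smooth fibres of $M_\tau(5)$, $\tau\in I$. It can be computed with $\omega_0$. So it is finite and independent of $t$, $A$ and $\omega$.

**Proposition 3.4.** *For any $A$ and $\varepsilon>0$, there is $t_0\geq1$ such that every $(t,A)$-bounded metric with $t\geq t_0$ satisfies*
$$|\xi_\alpha|^2_\omega\leq G_\alpha+\varepsilon\quad\text{on }M_\tau(2).$$

**Proof.** Put $v=|\xi_\alpha|^2_\omega$. We have $v\leq CT(\omega)\leq C$. Since $\xi_\alpha$ is holomorphic and $\omega$ is Ricci-flat, $\Delta_\omega v=|\nabla\xi_\alpha|^2$. Hence
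$$\sum_j|\xi_jv|^2\leq T(\omega)\,v\,|\nabla\xi_\alpha|^2\leq C\Delta_\omega v.$$

Let $\delta>0$. Choose a compact set $Q\subset B'\cap U(4)$ such that $\mu(M_\tau(3)\setminus f^{-1}(Q))\leq\delta$ for $\tau$ near $\tau_0$. Let $\zeta\geq0$ be a smooth function with compact support in $B'\cap U(5)$, equal to $1$ on $Q$. By (2.4), $|\Delta_\omega\zeta|\leq C_Qt^{-2}$. By (2.2),
$$\int_{f^{-1}(Q)}|v-\langle v\rangle|^2\mu\leq C_Q\int\zeta\,\Delta_\omega v\,\mu=C_Q\int v\,\Delta_\omega\zeta\,\mu\leq C_Qt^{-2}.$$

The function $(v-G_\alpha)_+$ is subharmonic, and it is at most $|v-\langle v\rangle|$ over $Q$. Proposition 3.3 gives
$$\sup_{M_\tau(2)}(v-G_\alpha)_+\leq C\delta+C_Qt^{-1},$$
where $C$ does not depend on $Q$. We choose first $\delta$ and then $t_0$. ∎

### 3.5 Higher derivatives

**Proposition 3.5.** *Fix $t$ and $A$. On $M_\tau(1)$, the $(t,A)$-bounded metrics are uniformly equivalent to $\omega_0$, and the potentials of Lemma 3.2 are bounded in every $C^k$-norm.*

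**Proof.** In this proof constants may depend on $t$. Put $u=\operatorname{tr}_\omega\omega_0$, so that $t^2\Delta_\omega\varphi=2m-u$. Proposition 3.3, applied to $C-\varphi$, shows that $\varphi$ is bounded on $M_\tau(2)$.

The Chern–Lu inequality gives $\Delta_\omega\log u\geq-C_1u$. For $\zeta=4-|z|^2$, (2.4) gives $\Delta_\omega\log\zeta\geq-C\zeta^{-2}$ on $M_\tau(2)$. The function
$$\log u-(C_1+1)t^2\varphi+2\log\zeta$$
attains its maximum on $M_\tau(2)$. At a maximum point we have $0\geq u-C-C\zeta^{-2}$, so $\zeta^2u\leq C$ there. Hence $\zeta^2u\leq C$ on all of $M_\tau(2)$.

With (2.4), this shows that $\omega$ and $\omega_0$ are uniformly equivalent on $M_\tau(3/2)$. The Evans–Krylov and Schauder estimates for the Monge–Ampère equation in (2.4) finish the proof. ∎

## 4 Convergence to a conical model

### 4.1 Conical integrable systems

Fix rational numbers $w_j\geq1$, and put $\delta_s(z)=(s^{w_j}z_j)$ for $s>0$. Choose $N>0$ with all $N/w_j\in\mathbb Z$, and put
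$$\rho=\Bigl(1+\sum_j|z_j|^{2N/w_j}\Bigr)^{1/2N}.$$

**Definition 4.1.** An integrable system $(M_0,\Omega_0,f,L)$ over $\mathbb C^m$ is *conical* if $\delta_s$ lifts to an action on $M_0$ by biholomorphisms with $\delta_s^*\Omega_0=s\Omega_0$ and $\delta_s^*L\simeq L$. A *model metric* on $M_0$ is an $L$-metric which is compatible with $\Omega_0$ and satisfies
$$|dz_j|\leq C\rho^{w_j-1}\qquad(j=1,\dots,m).\tag{4.1}$$

By (4.1), the proper function $\rho$ is Lipschitz. So a model metric is complete.

**Proposition 4.2.** *A conical integrable system has at most one model metric.*

**Proof.** Let $\omega$ and $\omega'$ be model metrics. Over each ball, $\omega'=\omega+dd^c\psi$. By Lemma 2.2, $\mathcal E_\omega(\psi)$ is pluriharmonic, so we may assume $\mathcal E_\omega(\psi)=0$. This normalization determines $\psi$, which is therefore defined on all of $M_0$. It has a zero on each smooth fibre. The two volume forms agree, so the inequality of arithmetic and geometric means gives
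$$\Delta_\omega\psi\geq0,\qquad\Delta_{\omega'}\psi\leq0.$$

*The function $\psi$ is bounded.* We apply §3 to the constant family. By (4.1), there is $A$ such that $\delta_t^*\omega$ and $\delta_t^*\omega'$ are $(t,A)$-bounded for all $t\geq1$. Put
$$\psi_t=\delta_t^*\psi,\qquad n(t)=\sup_{M_0(2)}|\psi_t|.$$
By (2.1) and (2.2), $|\psi_t|\leq C_Q$ over each compact set $Q\subset B'\cap U(5)$. We apply Proposition 3.3 to the positive part of $\psi_t$ with the first metric, and to its negative part with the second. This gives
$$n(t)\leq C\int_{M_0(3)}|\psi_t|\,\mu.\tag{4.2}$$

Let $\varphi$ be the potential of $\delta_t^*\omega$ from Lemma 3.2. Lemma 3.1 applies to both $\varphi$ and $\varphi+t^{-2}\psi_t$. With (4.2), we obtain $n(t)\leq Ct^2$.

Since $U(3)\subset\delta_2U(2)$, we have $|\psi_t|\leq n(2t)$ on $M_0(3)$. Choose $Q$ such that $M_0(3)\setminus f^{-1}(Q)$ has sufficiently small measure. Then (4.2) gives
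$$n(t)\leq\tfrac18n(2t)+C.$$
Iterating, $n(1)\leq8^{-k}n(2^k)+2C$, and likewise for any starting value $t$. The bound $n(t)\leq Ct^2$ makes the first term tend to $0$ as $k\to\infty$. So $\psi$ is bounded.

*The function $\psi$ is constant.* Put $D_t=\delta_tM_0(2)$ and fix $x\in f^{-1}(0)$. By Proposition 3.3 and (4.1), for either metric we have $D_t\subset B(x,Ct)\subset D_{C't}$. Moreover $\mu(D_t)=t^{2m}\mu(D_1)$.

By §2.3 applied to $\omega$, the mean of $\sup\psi-\psi$ over $B(x,Ct)$ tends to $0$. Hence so does its mean over $D_t$. Using $\omega'$, the same holds for $\psi-\inf\psi$. Adding the two, we obtain $\sup\psi=\inf\psi$. ∎

### 4.2 Main theorem

Choose an integer $\ell>0$ with all $\ell w_j\in\mathbb Z$, and put $\tau\cdot z=(\tau^{\ell w_j}z_j)$. Let $(M,\Omega,f,L)$ be an integrable system over a ball $B$ centred at $0$.

**Definition 4.3.** A conical integrable system $M_0$ is a *conical model* of $M$ if it is the fibre at $\tau=0$ of a family of integrable systems over
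$$\mathcal B=\{(z,\tau)\mid\tau\cdot z\in B\}$$
whose part over $\tau\neq0$ is the pull back of $(M,L)$ by $(z,\tau)\mapsto\tau\cdot z$, with $\Omega_\tau=\tau^{-\ell}\Omega$.

So for $\tau\neq0$, $M_\tau$ is the manifold $M$ with rescaled symplectic form and rescaled coordinates on the base.

**Theorem 4.4.** *Let $M_0$ be a conical model of $M$. Let $\omega_i$ be $L$-metrics on $M$ such that:*

- *$\omega_i$ is compatible with $t_i\Omega$, where $t_i\to\infty$;*
- *$(M,\omega_i)$ is an open subset of a complete Ricci-flat manifold;*
- *$t_i|dz_j|_{\omega_i}$ is bounded on compact sets, uniformly in $i$.*

*Then $M_0$ has a model metric, and $(M,\omega_i)$ converges to it around $f^{-1}(0)$.*

**Proof.** After multiplying the coordinates by a constant, we may assume $\overline{U(5)}\subset B$. We apply §3 with $I=[0,1]$.

*Estimates at all scales.* Let $0<s\leq1$ and $\tau=s^{1/\ell}$. As a metric on $M_\tau$, $\omega_i$ is compatible with $st_i\Omega_\tau$. In the coordinates of $M$, the supremum of its function $T$ on $M_\tau(5)$ is
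$$a_i(s)=\sup_{f^{-1}(\delta_sU(5))}\ t_i^2\sum_js^{2-2w_j}|dz_j|^2_{\omega_i}.$$
Put $w=\max w_j$ and $A_0=\sum_j(G_{dz_j}+1)$. Choose $A\geq9^wA_0$ such that $a_i(s)\leq A$ for all $i$ and $1/3\leq s\leq1$. Let $t_0$ be given by Proposition 3.4 for this $A$, for $\varepsilon=1$ and for the forms $dz_j$.

Suppose that $a_i(s)\leq A$ and $st_i\geq t_0$. Then $\omega_i$ is $(st_i,A)$-bounded on $M_\tau(5)$, and so $T\leq A_0$ on $M_\tau(2)$. Since $\delta_{1/3}U(5)\subset U(2)$, we obtain
$$a_i(s/3)\leq9^wA_0\leq A.$$
By induction, $a_i(s)\leq A$ whenever $t_0/t_i\leq s\leq1$.

Now regard $\omega_i$ as a metric on $M_{\tau_i}$, where $\tau_i=t_i^{-1/\ell}$. It is compatible with $\Omega_{\tau_i}$. In the coordinates of $M_{\tau_i}$, the estimate for $s=r/t_i$ reads
$$|dz_j|^2_{\omega_i}\leq Ar^{2w_j-2}\quad\text{over }\delta_rU(5),\qquad t_0\leq r\leq t_i.\tag{4.3}$$

*The limit.* A smooth lift of $\partial/\partial\operatorname{Re}\tau$ to $\mathcal X$ embeds larger and larger open subsets of $M_0$ in $M_\tau$ as $\tau\to0$. Under these embeddings the complex structures and symplectic forms converge. By properness, the fibres over $z=0$ remain in a fixed compact set.

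Fix any ball in $\mathbb C^m$, and rescale the coordinates linearly so that it lies in $U(1/2)$. By (4.3), for large $i$ the metrics $\omega_i$ are $(1,A')$-bounded, with $A'$ depending on the ball. We apply Proposition 3.5, with a small interval $[0,\varepsilon]$ as $I$. Along a subsequence, the metrics and their potentials converge smoothly over this ball.

A diagonal argument gives a limit on $M_0$. It is an $L$-metric compatible with $\Omega_0$, and it satisfies (4.1) by (4.3). By Proposition 4.2 it does not depend on the subsequence. Hence the whole sequence converges. ∎

## 5 Moduli spaces of sheaves

### 5.1 Preliminaries

#### 5.1.1 The two cases

We consider a holomorphic symplectic surface $(S,\Omega_S)$, a moduli space $Y$ of stable one-dimensional sheaves on it, and the support map $f$, in two cases.

- **(H)** $S=T^*X$, $Y=\mathcal M_H(X,n,\chi)$ and $f=\Phi_H$, by the spectral correspondence [Si].
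- **(K)** $S$, $Y$ and $f$ are as in §1.2.1.

Let $\Omega$ be Mukai's symplectic form, defined by the Yoneda product and Serre duality [Mu]. In case (H), it is a constant multiple of Hitchin's holomorphic symplectic form [DEL, BBG].

Let $\Gamma_c$ be the curve corresponding to a point $c$ of the base. Contraction of normal vector fields with $\Omega_S$ gives an isomorphism $v\mapsto\eta_v$ from the tangent space at $c$ to $H^0(\Gamma_c,\omega_{\Gamma_c})$. If $\Gamma_c$ is smooth, the tangent space of the fibre is $H^0(\Gamma_c,\omega_{\Gamma_c})^*$. After multiplying $\Omega$ by a constant, we have [DM]
$$\xi_\alpha(\eta_v)=\alpha(v).\tag{5.1}$$

Let $u\in K(S)$ have positive rank and satisfy $\chi(F\otimes u)=0$ for $F\in Y$. It defines the $\mathbb Q$-line bundle
$$L=(\det R\Gamma(F\otimes u))^{-1/\operatorname{rank}u},\tag{5.2}$$
which gives the principal polarization of the smooth fibres. In case (H), we take $u$ from $K(X)$. In case (K), the rational Picard group of $Y$ consists of determinant line bundles [Y, BM], so we may take $c_1(L)=\kappa$.

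#### 5.1.2 The estimate at the largest scale

**Lemma 5.1.** *The Hitchin system is conical for $\delta_s(E,\theta)=(E,s\theta)$. The form $\omega_H$ is its model metric for a positive multiple of $\Omega$. The model metric for any other non-zero multiple of $\Omega$ is holomorphically isometric to $\omega_H$.*

**Proof.** The coordinates on $H^0(X,K_X^j)$ have weight $j$. Compatibility is Hitchin's theorem. The form $\omega_H$ is the Chern form of a Quillen metric on $L$ multiplied by $\exp(-c\|\theta\|_{L^2}^2)$, by [BS].

It remains to prove (4.1). Fix a metric on $X$. The eigenvalues of $\theta$ are bounded by $C\rho$. By Simpson's main estimate (see [Mo3, Proposition 2.1]), the harmonic metric $h$ then satisfies $\sup_X|\theta|_h\leq C\rho$. Let $\dot\theta$ be the $(1,0)$-part of the harmonic representative of a tangent vector. The variation of $a_j$ satisfies $|\dot a_j|\leq C|\theta|_h^{j-1}|\dot\theta|_h$. Hence $\|\dot a_j\|_{L^2}\leq C\rho^{j-1}\|\dot\theta\|_{L^2}$, which is (4.1).

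The last claim follows by pulling back with the $\mathbb C^*$-action. ∎

**Lemma 5.2.** *Over any relatively compact coordinate ball of the base, the three conditions of Theorem 4.4 hold for $\delta_t^*\omega_H$ in case (H), and for $g_R$ in case (K).*

**Proof.** Case (H) follows from Lemma 5.1.

In case (K), $g_R$ has holonomy $Sp(m)$ [Be]. So its Kähler form $\omega_R$ is compatible with $t\Omega$ for some $t>0$. Integrating (2.4) over $Y$, we see that $t/R$ has a positive limit. Since $\mathcal O(1)$ is trivial over the ball, $\omega_R$ is an $L$-metric there. The Schwarz lemma of [T, Lemma 3.1] says that $f^*\omega_{\rm FS}\leq CR^{-2}\omega_R$ on $Y$ for $R\geq1$. This is the third condition. ∎

It remains to construct conical models. We use the following observation twice.

**Lemma 5.3.** *Let $\tau$ be a holomorphic function on a complex space $\mathcal X$. Suppose that the subspace $M_0=\tau^{-1}(0)$ is smooth of dimension $2m$, and that $\tau$ is a smooth morphism at a dense set of points of $M_0$. Then it is smooth at every point of $M_0$.*

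**Proof.** At a point of $M_0$, the dimension of $\mathcal X$ is at least $2m+1$, by semicontinuity. Its embedding dimension is at most $2m+1$, with equality only if $d\tau\neq0$. ∎

### 5.2 Multiple curves

**Theorem 5.4.** *In case (H) or (K), let $\Gamma=k\Sigma$ for a smooth connected curve $\Sigma$ of genus at least $2$. Then the metrics of Lemma 5.2 converge around $f^{-1}(\Gamma)$ to $(\mathcal M_H(\Sigma,k,\chi),g_H)$.*

**Proof.** We use the degeneration of [DEL]; see also [dCMS, Fra] for its smoothness and its symplectic form. Note that $\gcd(k,\chi)=1$, since otherwise there would be strictly semistable sheaves.

Let $\sigma$ be a section of $\mathcal O_S(\Sigma)$ defining $\Sigma$. The form $\Omega_S$ identifies $\mathcal O_S(\Sigma)|_\Sigma$ with $K_\Sigma$. For $1\leq j\leq k$, choose a subspace $W_j\subset H^0(S,\mathcal O_S(j\Sigma))$ which maps isomorphically onto $H^0(\Sigma,K_\Sigma^j)$.

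- In case (K), this is possible because $H^1(S,\mathcal O_S((j-1)\Sigma))=0$.
- In case (H), we take the sections which are polynomials of degree less than $n/k$ on the fibres of $T^*X$.

The curves
$$\sigma^k+\sum_{j=1}^kz_j\sigma^{k-j}=0\qquad(z_j\in W_j)$$
form an affine chart of $|\Gamma|$ in case (K). They form the whole Hitchin base in case (H), by division with remainder by $\sigma$. We give $W_j$ the weight $j$, and we take $\ell=1$.

Let $y$ be the tautological section on the total space of $\mathcal O_S(\Sigma)$. The equations $\sigma=\tau y$ define a smooth family of surfaces $S_\tau$, with $S_\tau\simeq S$ for $\tau\neq0$ and $S_0=T^*\Sigma$. If locally $\Omega_S=h(\sigma,x)\,d\sigma\wedge dx$, then on $S_\tau$ we have
$$\tau^{-1}\Omega_S=h(\tau y,x)\,dy\wedge dx.$$
So $\tau^{-1}\Omega_S$ extends to a relative symplectic form, which is the canonical form on $T^*\Sigma$ up to sign.

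Consider the compact curves $y^k+\sum z_jy^{k-j}=0$ in $S_\tau$. For $\tau\neq0$ this is the curve in $S$ with coordinates $\tau\cdot z$. For $\tau=0$ it is a spectral curve over $\Sigma$.

Let $\mathcal X$ be the relative moduli space of stable sheaves on the $S_\tau$ with Euler characteristic $\chi$ and with one of these curves as Fitting support. The polarization is pulled back from $S$. All semistable sheaves are stable, so $\mathcal X$ is proper over the space of $(z,\tau)$ [Si]. Its fibre at $\tau=0$ is $\mathcal M_H(\Sigma,k,\chi)$. Near a line bundle on a smooth curve, $\mathcal X$ is a relative Picard variety. By Lemma 5.3, $\tau$ is a submersion.

Mukai's pairing for the relative symplectic form gives $\Omega_\tau$, and (5.2) with the pull back of $u$ gives $L$. At $\tau=0$ these are the data of case (H) for $\Sigma$. In particular, $L$ is ample on all fibres. Hence $\mathcal M_H(\Sigma,k,\chi)$ is a conical model. We conclude by Theorem 4.4, Lemma 5.1 and Lemma 5.2. ∎

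### 5.3 Cuspidal curves

Let $\Gamma$ be as in Theorem 1.4(1). Over a small neighbourhood of the point $\Gamma$, which we call $0$, the curves are integral and $Y$ is their relative compactified Jacobian.

#### 5.3.1 Weighted coordinates

Consider one singular point, of type $(p,q)$. By versality, there are coordinates $(x,y)$ on $S$, depending holomorphically on $c$, in which $\Gamma_c$ is given by
$$\Pi=y^p-x^q+\sum_{a\leq q-2,\ b\leq p-2}u_{ab}(c)\,x^ay^b=0,\qquad u_{ab}(0)=0.$$
We put
$$N_{ab}=pq-ap-bq,\qquad w_{ab}=\frac{N_{ab}}{p+q},\qquad\eta_{ab}=\frac{x^ay^b\,dx}{\partial_y\Pi}.$$
Since $p$ and $q$ are coprime, no $w_{ab}$ is a positive integer. We have $w_{ab}>1$ exactly when $(a,b)\in I_{p,q}$. The parametrization $x=s^p$, $y=s^q$ shows that $\eta_{ab}$ is holomorphic on $\widetilde\Gamma$ if $w_{ab}<1$. The monomials indexed by $I_{p,q}$ form a basis of the local ring of $\Gamma$ modulo the conductor.

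Write $\Omega_S=h\,dx\wedge dy$. Differentiating $\Pi$, we obtain, up to a fixed sign,
$$\eta_v=h\sum v(u_{ab})\,\eta_{ab}+h\,\bigl(v(y)\,dx-v(x)\,dy\bigr).\tag{5.3}$$

Take the functions $u_{ab}$ with $w_{ab}>1$, for all the singular points. There are $m-\tilde g$ of them, where $\tilde g$ is the genus of $\widetilde\Gamma$. By (5.3), the common kernel of their differentials at $0$ injects into $H^0(\widetilde\Gamma,K_{\widetilde\Gamma})$. Hence these differentials are independent, and the kernel is isomorphic to that space.

We use these functions as coordinates, with weights $w_{ab}$. We add $\tilde g$ further coordinates of weight $1$. Let $B$ be a small ball in these coordinates $z$, and let $\ell$ be divisible by all $p_i+q_i$.

#### 5.3.2 The conical model

The space $\mathcal N_{p,q}$ is smooth. Indeed, by [FGS, §B], the relative compactified Jacobian of a family of integral locally planar curves over a smooth base is smooth along a fibre if the first-order deformations surject onto the quotient of the structure sheaf by the conductor. This holds for (1.1) at $c=0$. The $\mathbb C^*$-action with weights $p,q,N_{ab}$ on $x,y,c_{ab}$ then gives smoothness everywhere. The theta bundle of $\mathcal N_{p,q}$, normalized at the point at infinity, is invariant under this action and ample on the fibres [So].

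**Proposition 5.5.** *The product $M_0=T^*\mathrm{Jac}(\widetilde\Gamma)\times\prod_i\mathcal N_{p_i,q_i}$ is a conical model of $Y$ over $B$. Its polarization is a product of theta bundles, and its symplectic form is a sum of forms on the factors. The form on $\mathcal N_{p,q}$ has weight $p+q$ for the $\mathbb C^*$-action, and up to a constant factor it depends only on $(p,q)$.*

**Proof.** *The curves.* We pull back the family of curves by $(z,\tau)\mapsto\tau\cdot z$. At each singular point, put $\epsilon=\tau^{\ell/(p+q)}$. The function $\epsilon^{-N_{ab}}u_{ab}(\tau\cdot z)$ is holomorphic. If $w_{ab}>1$, it is the coordinate $z_{ab}$. If $w_{ab}<1$, it vanishes at $\tau=0$, because $u_{ab}(\tau\cdot z)$ is divisible by $\tau^\ell$.

We blow up $(x,y,\epsilon)$ with weights $(p,q,1)$ and take the strict transform, as in local stable reduction [Ha]. This changes nothing for $\tau\neq0$. In the chart $x=\epsilon^px'$, $y=\epsilon^qy'$, the curve at $\tau=0$ is (1.1) with $c_{ab}=z_{ab}$. We call it a tail.

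Near the point at infinity of the tail, we use the chart
$$x=r^pe^i,\qquad y=r^qe^j,\qquad\epsilon=rr',$$
where $e$ is a coordinate near $1$ and $pj-qi=1$. For $N_{ab}>0$ we have $u_{ab}r^{-N_{ab}}=(\epsilon^{-N_{ab}}u_{ab})\,r'^{N_{ab}}$. So the equation takes the form $e=1+O(r,r')$, and it can be solved for $e$. The family is then $rr'=\epsilon$. We have obtained a flat family of locally planar curves. Its members at $\tau=0$ consist of $\widetilde\Gamma$ and the tails, each attached at one node.

*The sheaves.* Let $\mathcal X\to\mathcal B$ parametrize the torsion-free sheaves of rank one and Euler characteristic $\chi$ on these curves which, at $\tau=0$, are invertible at the attaching nodes and have degree $0$ on the tails. The attaching nodes are separating and the components are integral. So these are the stable sheaves for a suitable polarization with no strictly semistable sheaves. Hence $\mathcal X$ is proper over $\mathcal B$, by [E] applied locally to an algebraic versal family.

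The fibre at $\tau=0$ is $M_0$. Line bundles are unobstructed, so $\tau$ is a submersion by Lemma 5.3. We define $L$ by (5.2). The class $u$ is trivial on the tails, and the determinant of cohomology is multiplicative in exact sequences. So $L|_{M_0}$ is the product of the theta bundles of the $\mathcal N_{p_i,q_i}$ and a $\mathbb Q$-line bundle in the theta class of $\mathrm{Jac}(\widetilde\Gamma)$.

*The symplectic form.* By (5.1), for $\tau\neq0$ the Hamiltonian vector fields $\xi_j$ of $\Omega_\tau=\tau^{-\ell}\Omega$ are dual to the forms
$$\eta_j^\tau=\tau^{\ell(w_j-1)}\eta_{\partial/\partial z_j}.$$
On the chart of a tail, $\eta_{ab}(x,y)=\tau^{\ell(1-w_{ab})}\eta_{ab}(x',y')$. By (5.3), the $\eta_j^\tau$ have the following limits at $\tau=0$.

- If $z_j=z_{ab}$, the limit is $h(0)\,\eta_{ab}(x',y')$ on the corresponding tail, and $0$ on the other components.
- If $w_j=1$, the limit is $0$ on the tails. On $\widetilde\Gamma$, these limits form a basis of $H^0(\widetilde\Gamma,K_{\widetilde\Gamma})$.

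The singular points of the curves at $\tau=0$ have codimension at least $2$ in the total space of curves, which is Cohen–Macaulay. Hence the $\eta_j^\tau$ extend to a frame of the direct image of the relative dualizing sheaf.

Let $\sigma$ be a section of $Y$ over $B$ given by a divisor disjoint from the singular points. It induces a section of $\mathcal X$ which is trivial on the tails. Near a point $(z,0)$ with smooth tails, $\mathcal X$ is a family of abelian varieties. The frame $\eta_j^\tau$ and the section $\sigma$ give linear coordinates $y_j$ on the universal covers of the fibres. For $\tau\neq0$, we have $\xi_j=\partial/\partial y_j$. Since $\Omega_\tau$ is closed,
$$\Omega_\tau=\sum_jdy_j\wedge dz_j+\tau^{-\ell}(\tau\cdot)^*\sigma^*\Omega.$$
All weights are at least $1$, so the last term is divisible by $\tau^\ell$. Therefore $\Omega_\tau$ extends over these points, with $\Omega_0=\sum dy_j\wedge dz_j$.

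The rest of $M_0$ has codimension at least $2$ in $\mathcal X$. By Hartogs' theorem the form extends to $\mathcal X$. It is non-degenerate, because the zero set of its top power would be a divisor.

The formula for $\Omega_0$ shows that it is a sum of forms on the factors, of the stated kind. The weight of $\sum dz_{ab}\otimes\eta_{ab}$ is $p+q$. So $M_0$ is conical, with $\delta_s$ acting on $\mathcal N_{p,q}$ by $s^{1/(p+q)}\in\mathbb C^*$. ∎

#### 5.3.3 The limit metric

**Theorem 5.6.** *Each $\mathcal N_{p_i,q_i}$ has a model metric $g_{p_i,q_i}$. The metrics of Lemma 5.2 converge around $f^{-1}(\Gamma)$ to the product of these metrics and the flat metric on $T^*\mathrm{Jac}(\widetilde\Gamma)$.*

**Proof.** By Theorem 4.4 and Proposition 5.5, the metrics converge to the model metric $\omega$ of $M_0$. We must show that it is a product.

The involution $-1$ acts symplectically on $T^*\mathrm{Jac}(\widetilde\Gamma)$ with isolated fixed points. The $(p+q)$-th roots of unity act symplectically on $\mathcal N_{p,q}$. No $w_{ab}$ with $(a,b)\in I_{p,q}$ is an integer, so their fixed locus lies in the fibre over $0$. It contains the trivial line bundle. It is a compact complex symplectic manifold, and the symplectic form is exact because it has non-zero weight. Hence this fixed locus is finite.

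These finite groups preserve the set of $L$-metrics and the condition (4.1). By Proposition 4.2 they act by isometries of $\omega$. Consider the product of the groups belonging to all factors except $\mathcal N_{p_i,q_i}$. A component of its fixed locus is a copy of $\mathcal N_{p_i,q_i}$, and it is a hyperkähler submanifold. The restriction of $\omega$ to it is a model metric $g_{p_i,q_i}$.

The product of these metrics and the flat metric is a model metric on $M_0$. So it equals $\omega$. Finally, the constant factor in the symplectic form of $\mathcal N_{p,q}$ can be removed by the $\mathbb C^*$-action. By Proposition 4.2, $g_{p,q}$ depends only on $(p,q)$ up to holomorphic isometry. ∎

### 5.4 Collapsing

**Proposition 5.7.** *Let $\Gamma$ be as in Theorem 1.4(2). For the metrics of Lemma 5.2, the volumes of the unit balls centred on $f^{-1}(\Gamma)$ tend to $0$.*

**Proof.** Let $\gamma$ be a small loop around the singular point in the given branch. It moves to the nearby curves $\Gamma_c$. The formula $\alpha(v)=\int_\gamma\eta_v$ defines a holomorphic $1$-form near $0$ in the base, and it is non-zero by assumption. By (5.1), $\xi_\alpha$ is the lattice vector $\gamma$ on each smooth fibre. So its real flow has period $1$.

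The mean $\langle|\xi_\alpha|^2\rangle$ is the squared length of $\gamma$ for the flat metric in the theta class. Up to a constant, this is
$$\sup\Bigl\{\Bigl|\int_\gamma\eta\Bigr|^2\ \Big|\ \eta\in H^0(\Gamma_c,K_{\Gamma_c}),\ \|\eta\|_{L^2}=1\Bigr\}.$$
By the Cauchy–Schwarz inequality, it is at most $C/\Lambda$ if $\Gamma_c$ contains an annulus of modulus $\Lambda$ whose core is homologous to $\gamma$. The punctured branch contains annuli of any modulus, and they persist in nearby curves. Hence $\langle|\xi_\alpha|^2\rangle\to0$ as $c\to0$.

We apply Proposition 3.4 to the constant family over smaller and smaller balls. By Lemma 5.2, a metric ball of radius $2$ centred on $f^{-1}(\Gamma)$ eventually lies over any given neighbourhood of $0$. So $|\xi_\alpha|\to0$ uniformly on such metric balls.

Suppose that the volumes of the unit balls are bounded below along a sequence. By [CC, §7], a subsequence converges smoothly near a regular point of its Gromov–Hausdorff limit. This gives coordinate balls of fixed size, inside the balls of radius $2$, on which the geometry is uniformly bounded. There $\xi_\alpha\to0$ in $C^1$, by elliptic estimates.

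A Euclidean vector field with Lipschitz constant less than $2\pi$ has no non-constant orbit of period $1$ [Yo]. Hence $\xi_\alpha$ vanishes on an open set. This contradicts $\alpha\neq0$. ∎
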